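\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,esint,hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\h}{{\sf h}}
\newcommand{\D}{{\sf D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\LL}{\mathscr L^2(\pi)}
\newcommand{\HH}{\mathscr H^{1,2}(\pi)}
\newcommand{\WW}{\mathscr W^{1,2}(\pi)}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\newcommand{\fr}{\hfill$\blacksquare$}
\newcommand{\step}[1]{\par\smallskip\noindent{\sc #1}}
\newtheorem{theorem}{Theorem}[section]
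\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Parallel transport on ${\sf RCD}(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove existence and uniqueness of parallel transport on every $\RCD(K,\infty)$ space, along flows of Sobolev vector fields with bounded divergence and along Wasserstein geodesics, endpoints included. No dimension bound or non-collapsing assumption is made. It follows that the tangent module of an $\RCD(K,\infty)$ space has constant dimension. We also extend to these spaces the second order differentiation formula along geodesics.

In finite dimension we settle the problem for all Lipschitz test plans: parallel transport exists if and only if almost every curve stays in the regular set.
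\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
To move a tangent vector along a curve of a smooth manifold without turning it, one solves a linear ODE for its components in a chart. A space with a synthetic lower Ricci bound may be collapsed or infinite dimensional, and need not have useful charts. It does carry a covariant derivative \cite{Gig18}, and this paper asks when that derivative can be integrated.

For Alexandrov spaces, Petrunin \cite{Pet98} constructed a parallel transport along geodesics. For $\RCD$ spaces the problem was formulated by Gigli and Pasqualetto \cite{GP20}, who replaced the single curve with a Lipschitz test plan $\pi$. They introduced two Sobolev spaces $\HH\subset\WW$ of vector fields along $\pi$, defined by approximation and by duality. They proved uniqueness of parallel transport in the smaller one, and expressed the belief that existence always holds. Caputo, Gigli and Pasqualetto \cite{CGP21} obtained existence in the larger one. Their main theorem gives both existence and uniqueness, in an intermediate space, when
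\begin{itemize}
\item[-] the space is a non-collapsed $\RCD(K,N)$ space, and
\item[-] $\pi$ is induced by the flow of a Sobolev vector field with bounded length, bounded divergence and bounded support.
\end{itemize}
This covers Wasserstein geodesics once a neighbourhood of the endpoints is removed. We know of no later result that drops the first assumption.

\bigskip

Let us say that parallel transport is \emph{well posed} along $\pi$ if the Cauchy problem for the covariant derivative along $\pi$ is uniquely solvable in $\HH$ and, moreover, $\HH=\WW$ (Definition \ref{def:wp}). We prove the following.
\begin{itemize}
\item[i)] On every $\RCD(K,\infty)$ space, parallel transport is well posed along the flow of any Sobolev vector field with bounded length and bounded divergence (Theorem \ref{thm:flow}).
\item[ii)] On every $\RCD(K,\infty)$ space, it is well posed along the whole Wasserstein geodesic between two measures with bounded densities and bounded supports (Theorem \ref{thm:geo}). The velocity of the geodesic is parallel (Theorem \ref{thm:second}).
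\item[iii)] On an $\RCD(K,N)$ space with $N<\infty$, it is well posed along a Lipschitz test plan if and only if almost every curve is contained in the regular set. Otherwise existence fails (Theorem \ref{thm:finite}).
\end{itemize}
By iii), existence along \emph{all} Lipschitz test plans is false, already on an interval. It is true on non-collapsed spaces without boundary.

Two consequences of ii) deserve mention. First, the tangent module of an $\RCD(K,\infty)$ space has constant dimension (Corollary \ref{cor:dim}). Constancy of the dimension is due to Colding and Naber \cite{CN12} for Ricci limits and to Bru\`e and Semola \cite{BS20} for $N<\infty$. For $N=\infty$, Brena and Gennaioli \cite{BG26} recently obtained it for $n$-rectifiable spaces with reference measure $\mathcal H^n$. Second, we get the second order differentiation formula along geodesics, proved by Gigli and Tamanini \cite{GT21} for $N<\infty$.

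\bigskip

Let us describe the method. The construction in \cite{CGP21} differentiates the flow map, using the estimates of \cite{BDS22}, and this is where non-collapsing enters. We never differentiate the flow. We transport a bounded function that oscillates at scale $\sqrt\eps$, obtaining a solution $\nu_t$ of the continuity equation, and consider the vector field
\[
\sqrt\eps\,\nabla(1-\eps\Delta)^{-1}\nu_t .
\]
It is bounded uniformly in $\eps$. So is the $L^2$ norm of its derivative along the flow, by a resolvent version of the commutator estimate of Ambrosio and Trevisan \cite{AT14}. A suitable choice of the phase lets us prescribe its direction at any given time. A logarithmic estimate, in the spirit of Crippa and De Lellis \cite{CDL08}, then gives uniqueness of weak solutions, and existence of strong solutions follows by duality.

In finite dimension, the interior of a geodesic is turned into a flow by Laplacian comparison and a double obstacle problem, as done by Gigli and Mosconi \cite{GM15}. For $N=\infty$ there is no Laplacian comparison, and we prove a substitute: a Kantorovich potential can be changed on a set of small measure so that its Hopf--Lax transform has Laplacian bounded above (Proposition \ref{prop:abp}). The proof uses optimal transport with a density constraint, as in the crowd motion model of \cite{MRS10}, and is related to the ABP-type arguments of \cite{Cab97,Gig22}.

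\bigskip

Some questions are left open. For $N=\infty$ we have no geometric description of all the plans along which transport exists. As in \cite{CGP21}, the Sobolev norm of the vector field must be square integrable in time, so integrable norms are covered only after a change of time. We do not compare our transport with Petrunin's.

\section{Preliminaries}
\subsection{Differential calculus on \texorpdfstring{$\RCD(K,\infty)$}{RCD} spaces}
Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space with $\supp\mm=\X$. Decreasing $K$, we assume $K\le0$. We use the calculus of \cite{Gig18}. In particular, $H^{1,2}_C(T\X)$ is the closure of the space ${\rm TestV}(\X)$ of test vector fields in $W^{1,2}_C(T\X)$. We write $\|\cdot\|_p$ for the $L^p(\mm)$ norm of a function, or of the pointwise norm of a tensor.

The heat flow $\h_s$ preserves mass and satisfies (see \cite{AGS14,AGMR15})
\begin{equation}\label{eq:contr}
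W_2(\h_s\delta_x,\h_s\delta_y)\le e^{-Ks}\sfd(x,y),\qquad \Lip(\h_sf)\le C_K(s\wedge1)^{-1/2}\|f\|_\infty .
\end{equation}
For $\nu,\nu'\in\mathscr P_2(\X)$ with finite entropy it also satisfies
\begin{equation}\label{eq:evi}
\limsup_{s\downarrow0}\frac{W_2^2(\h_s\nu,\nu')-W_2^2(\nu,\nu')}{2s}\le\Ent(\nu')-\Ent(\nu)-\frac K2W_2^2(\nu,\nu').
\end{equation}
For $\eps\in(0,1]$ put
\[
R_\eps:=(1-\eps\Delta)^{-1}=\int_0^\infty e^{-s}\h_{\eps s}\,\d s,\qquad \|u\|_{(\eps)}^2:=\int u^2+\eps|\nabla u|^2\,\d\mm .
\]
The definition and \eqref{eq:contr} give, with a new constant $C_K$,
\begin{equation}\label{eq:res}
\|R_\eps f\|_{(\eps)}\le\|f\|_2,\qquad\sqrt\eps\,\Lip(R_\eps f)\le C_K\|f\|_\infty .
\end{equation}
Hence $\mathcal A:=\{u\in D(\Delta):u,\Delta u\in L^\infty\}$ is an algebra of Lipschitz functions. It is dense in $D(\Delta)$ and in $W^{1,2}(\X)$.

For $u\in D(\Delta)$ we have $\nabla u\in H^{1,2}_C(T\X)$ and $\|\Hess u\|_2^2\le\|\Delta u\|_2^2-K\|\nabla u\|_2^2$. If $u\in\mathcal A$ and $w\in W^{1,2}_C(T\X)$ is bounded, then $\la\nabla u,w\ra\in W^{1,2}(\X)$ and
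\begin{equation}\label{eq:leib}
\d\la\nabla u,w\ra=\Hess u(w,\cdot)+\la\nabla_{\cdot}w,\nabla u\ra .
\end{equation}
For test functions this is in \cite{Gig18}, and it extends to $\mathcal A$ by approximating $u$ with $\h_su$.

For $f$ bounded and Lipschitz, $\Delta f\le\Lambda$ means that $-\int\la\nabla f,\nabla\phi\ra\,\d\mm\le\Lambda\int\phi\,\d\mm$ for all Lipschitz $\phi\ge0$ with bounded support. If $f\in W^{1,2}(\X)$, by density we can use any non-negative $\phi\in W^{1,2}\cap L^1$. For bounded Lipschitz $f$ and Lipschitz $\phi$ with bounded support,
\begin{equation}\label{eq:gen}
\lim_{s\downarrow0}\frac1s\int(\h_sf-f)\phi\,\d\mm=-\int\la\nabla f,\nabla\phi\ra\,\d\mm .
\end{equation}
Indeed, the identity $\int(\h_sf-f)\phi\,\d\mm=-\int_0^s\!\int\la\nabla\h_rf,\nabla\phi\ra\,\d\mm\,\d r$ extends from $W^{1,2}(\X)$ to such $f$ by cut-off. Moreover, the $\h_rf$ are equi-Lipschitz and converge pointwise to $f$ as $r\downarrow0$, so their gradients converge weakly on bounded sets.

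\subsection{Vector fields along a test plan}
We recall the framework of \cite{GP20}. A \emph{Lipschitz test plan} is a probability measure $\pi$ on $C([0,1],\X)$, concentrated on equi-Lipschitz curves, such that $(\e_t)_*\pi\le C\mm$ for all $t$. Here $\e_t(\gamma):=\gamma_t$. Its velocity $\pi'_t\in\e_t^*L^2(T\X)$ has the metric speed as pointwise norm. For $f\in W^{1,2}(\X)$,
\begin{equation}\label{eq:speed}
\|f\circ\e_s-f\circ\e_t\|_{L^2(\pi)}\le C|s-t|\,\|\nabla f\|_2,\qquad \frac{\d}{\d t}f\circ\e_t=\la\e_t^*\nabla f,\pi'_t\ra\ \text{ in }L^2(\pi)\text{ for a.e.\ }t.
\end{equation}
By the first estimate and separability, the exceptional set of times can be taken independent of $f$.

The measurable families $V_t\in\e_t^*L^2(T\X)$ with $\int_0^1\!\int|V_t|^2\,\d\pi\,\d t<\infty$ form a separable Hilbert space $\LL$. A \emph{test field along $\pi$} is a finite sum of terms $\varphi(t)\one_A\,\e_t^*v$, with $\varphi$ Lipschitz, $A$ a Borel set of curves and $v\in{\rm TestV}(\X)$. Its derivative is defined by
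\[
\D(\varphi\one_A\,\e_t^*v):=\varphi'\one_A\,\e_t^*v+\varphi\one_A\nabla_{\pi'_t}v .
\]
We say that $V\in\LL$ belongs to $\WW$, with derivative $\D V\in\LL$, if $\la V,\D Z\ra_{\LL}=-\la\D V,Z\ra_{\LL}$ for all test fields $Z$ that vanish for $t$ near $0$ and $1$. The closure of the test fields in $\WW$ is $\HH$. It is stable under multiplication by $L^\infty(\pi)$ functions and by Lipschitz functions of $t$.

Each $Z\in\HH$ has a continuous representative, which we always use, and $Z\mapsto Z_t\in\e_t^*L^2(T\X)$ is continuous for every $t$. For $Z,Y\in\HH$ the curve $t\mapsto\la Z_t,Y_t\ra\in L^1(\pi)$ is absolutely continuous and
\begin{equation}\label{eq:metric}
\frac{\d}{\d t}\la Z_t,Y_t\ra=\la\D Z_t,Y_t\ra+\la Z_t,\D Y_t\ra,\qquad\text{so that}\qquad\big|\|Z_t\|-\|Z_s\|\big|\le\Big|\int_s^t\|\D Z_r\|\,\d r\Big|.
\end{equation}
Finally, if $(v_t)\in W^{1,2}([0,1],L^2(T\X))\cap L^2([0,1],H^{1,2}_C(T\X))$, then
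\begin{equation}\label{eq:pull}
(\e_t^*v_t)\in\HH,\qquad\D(\e_t^*v_t)=\e_t^*\dot v_t+\nabla_{\pi'_t}v_t .
\end{equation}
To see this, mollify in time and approximate with piecewise affine curves in ${\rm TestV}(\X)$.

\begin{definition}[Parallel transport]\label{def:wp}
A parallel transport along $\pi$ is a field $V\in\HH$ with $\D V=0$. We say that parallel transport is \emph{well posed} along $\pi$ if:
\begin{itemize}
\item[a)] for all $\tau\in[0,1]$, $\bar V\in\e_\tau^*L^2(T\X)$ and $Y\in\LL$ there is a unique $V\in\HH$ with $\D V=Y$ and $V_\tau=\bar V$;
\item[b)] $\HH=\WW$.
\end{itemize}
\end{definition}
In this case, by \eqref{eq:metric}, the maps $V_\tau\mapsto V_t$ obtained for $Y=0$ are isomorphisms of Hilbert $L^\infty(\pi)$-modules.

\subsection{Regular Lagrangian flows}
Call $(w_t)\in L^2([0,1],W^{1,2}_C(T\X))$ \emph{admissible} if $w_t\in D(\div)$ for a.e.\ $t$ and $|w_t|,\div w_t\in L^\infty([0,1]\times\X)$. The following is due to Ambrosio and Trevisan \cite{AT14}; see also \cite[Section 2.2]{CGP21}.

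\begin{theorem}\label{thm:AT}
An admissible field has a unique regular Lagrangian flow $(F_t^s)_{t,s\in[0,1]}$. It satisfies $(F_t^s)_*\mm\le C\mm$ and, $\mm$-a.e.,
\[
F_r^s\circ F_t^r=F_t^s,\qquad f\circ F_t^s-f=\int_t^s\la\nabla f,w_r\ra\circ F_t^r\,\d r\quad\text{for }f\in W^{1,2}(\X).
\]
The test plans with $\pi'_t=\e_t^*w_t$ for a.e.\ $t$ are exactly the plans $\pi_\mu:=(F_0^\cdot)_*\mu$, where $\mu\in\mathscr P(\X)$ has bounded density. In particular, each $\e_t$ is essentially injective for such a plan.
\end{theorem}

\section{Functional analytic tools}
In this section $\pi$ is a Lipschitz test plan.

\subsection{A criterion for well-posedness}
It is enough to extend unit vectors to fields whose derivative is uniformly bounded, rather than zero.

\begin{definition}[Good pairs]
Let $A$ be a Borel set of curves and $I=[a,b]\subset[0,1]$. The pair $(A,I)$ is \emph{good} if there is $C$ with the following property. For every $\tau\in I$ and every $v\in\e_\tau^*L^2(T\X)$ with $|v|\in\{0,1\}$ $\pi$-a.e., there are $Z^k\in\HH$ such that
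\[
\one_AZ^k_\tau\to\one_Av\quad\text{in }\e_\tau^*L^2(T\X),\qquad\int_I\int_A|\D Z^k_t|^2\,\d\pi\,\d t\le C .
\]
\end{definition}

\begin{proposition}\label{prop:crit}
Let $(A_j,I_j)$, $j\in\N$, be good pairs. Assume that for $\pi$-a.e.\ $\gamma$ the interiors, relative to $[0,1]$, of the intervals $I_j$ with $\gamma\in A_j$ cover $[0,1]$. Then parallel transport is well posed along $\pi$.
\end{proposition}
\begin{proof}
\step{Step 1: uniqueness of weak solutions.} We claim that
\begin{equation}\label{eq:dense}
\{\D Z:Z\in\HH,\ Z_1=0\}\quad\text{and}\quad\{\D Z:Z\in\HH,\ Z_0=0\}\quad\text{are dense in }\LL .
\end{equation}
By symmetry it suffices to show that any $V\in\LL$ orthogonal to the first set vanishes. Testing with $\varphi(t)\one_BZ$, where $\varphi(1)=0$ and $Z\in\HH$, we get for a.e.\ $\tau$
\begin{equation}\label{eq:weak}
\la V_\tau,Z_\tau\ra=\int_0^\tau\la V_t,\D Z_t\ra\,\d t\qquad\pi\text{-a.e.}
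\end{equation}
Both sides depend continuously on $Z$ in the separable space $\HH$. So for a.e.\ $\tau$ this holds for all $Z$.

Put $y(t):=\int_0^t|V_s|^2\,\d s$, a function of $\gamma$. Let $(A,[a,b])$ be good and $A':=A\cap\{y(a)=0\}$. For a.e.\ $\tau\in[a,b]$, \eqref{eq:weak} gives
\[
\la V_\tau,Z_\tau\ra^2\le y(\tau)\int_a^b|\D Z_t|^2\,\d t\qquad\text{on }A'.
\]
Apply this to the fields $Z^k$ associated with $v:=V_\tau/|V_\tau|$, where $v:=0$ on $\{V_\tau=0\}$. By Fatou's lemma, for every $\delta>0$,
\[
\int_{A'}\frac{|V_\tau|^2}{y(\tau)+\delta}\,\d\pi\le C .
\]
Integrating in $\tau$ gives $\int_{A'}\log(1+y(b)/\delta)\,\d\pi\le C$. Letting $\delta\downarrow0$, we find $y(b)=0$ a.e.\ on $A'$.

Thus, for $\pi$-a.e.\ $\gamma$ and every $j$ with $\gamma\in A_j$, if $y$ vanishes at the left endpoint of $I_j$ then it vanishes on $I_j$. By the covering assumption, the largest zero of $y$ is $1$. Hence $V=0$.

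\step{Step 2: \eqref{eq:dense} implies well-posedness.} Uniqueness in a) follows from \eqref{eq:metric}. The same estimate shows that the two sets in \eqref{eq:dense} are closed, so both equal $\LL$. Adding test fields, whose values at time $\tau$ are dense in $\e_\tau^*L^2(T\X)$, and using \eqref{eq:metric} again, we obtain a) for $\tau=0,1$.

For general $\tau$ we may assume, by density, that $\bar V=Z_\tau$ with $Z\in\HH$. First solve
\[
\D V'=\one_{[0,\tau]}\D Z+\one_{[\tau,1]}Y,\qquad V'_0=Z_0,
\]
and then solve $\D V=Y$ with $V_1=V'_1$. By \eqref{eq:metric}, $V_\tau=V'_\tau=Z_\tau$.

For b), let $V\in\WW$. Subtracting elements of $\HH$, we may assume that $\D V=0$ and that $V$ is orthogonal in $\LL$ to the closed space of parallel transports. If $P$ is a parallel transport, the function $t\mapsto\int\la V_t,P_t\ra\,\d\pi$ has zero distributional derivative and zero mean, so it vanishes a.e. Let $P_0$ vary in a countable dense set. By a), the corresponding $P_t$ are dense for every $t$. Hence $V=0$.
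\end{proof}

\subsection{Two estimates for the resolvent}
The first lemma controls the derivative along the flow of a regularized solution of the continuity equation.

\begin{lemma}\label{le:comm}
Let $(w_t)$ be admissible, and assume $\pi'_t=\e_t^*w_t$ $\pi$-a.e.\ on a Borel set $A$, for a.e.\ $t$. Let $\|\nu_t\|_2+\|\nu_t\|_\infty\le M$ for all $t$, and
\[
\int\phi\,(\nu_t-\nu_s)\,\d\mm=\int_s^t\!\int\nu_r\la\nabla\phi,w_r\ra\,\d\mm\,\d r\qquad\forall s,t\in[0,1],\ \phi\in W^{1,2}(\X).
\]
Then, for $\eps\in(0,1]$, the field $Z_t:=\sqrt\eps\,\e_t^*\nabla R_\eps\nu_t$ belongs to $\HH$ and
\[
\int_0^1\!\int_A|\D Z_t|^2\,\d\pi\,\d t\le CM^2\int_0^1\|\nabla w_t\|_2^2+\|\div w_t\|_\infty^2\,\d t,
\]
where $C$ depends only on $K$ and $\pi$.
\end{lemma}
\begin{proof}
Put $u_t:=R_\eps\nu_t\in\mathcal A$, and let $(\cdot,\cdot)_\eps$ be the scalar product of $\|\cdot\|_{(\eps)}$. We have $(u_t,\phi)_\eps=\int\nu_t\phi\,\d\mm$. So the curve $(u_t)$ is Lipschitz in $W^{1,2}(\X)$, and it is bounded in $D(\Delta)$. By \eqref{eq:pull}, $Z\in\HH$.

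Fix a time at which $u$ is differentiable and omit it from the notation. By \eqref{eq:leib}, the function $r:=\dot u+\la w,\nabla u\ra$ is in $W^{1,2}(\X)$, and on $A$
\begin{equation}\label{eq:DZ}
\D Z=\sqrt\eps\,\e_t^*\big(\nabla\dot u+\Hess u(w,\cdot)\big)=\sqrt\eps\,\e_t^*\big(\nabla r-\la\nabla_\cdot w,\nabla u\ra\big).
\end{equation}
For $\phi\in\mathcal A$ we have $(\dot u,\phi)_\eps=\int\nu\la w,\nabla\phi\ra\,\d\mm=(u,\la w,\nabla\phi\ra)_\eps$. Using \eqref{eq:leib} we get
\[
\begin{split}
(r,\phi)_\eps&=(u,\la w,\nabla\phi\ra)_\eps+(\phi,\la w,\nabla u\ra)_\eps\\
&=\int\big\la w,\nabla\big(u\phi+\eps\la\nabla u,\nabla\phi\ra\big)\big\ra+\eps\la\nabla_{\nabla u}w,\nabla\phi\ra+\eps\la\nabla_{\nabla\phi}w,\nabla u\ra\,\d\mm .
\end{split}
\]
Integrating the first term by parts and using \eqref{eq:res},
\[
|(r,\phi)_\eps|\le\Big(\|\div w\|_\infty\|u\|_{(\eps)}+2\sqrt\eps\,\|\nabla u\|_\infty\|\nabla w\|_2\Big)\|\phi\|_{(\eps)}\le M\big(\|\div w\|_\infty+2C_K\|\nabla w\|_2\big)\|\phi\|_{(\eps)} .
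\]
By density of $\mathcal A$, this bounds $\|r\|_{(\eps)}$, hence $\sqrt\eps\,\|\nabla r\|_2$. The last term in \eqref{eq:DZ} satisfies $\sqrt\eps\,\|\la\nabla_\cdot w,\nabla u\ra\|_2\le C_KM\|\nabla w\|_2$. The bound $(\e_t)_*\pi\le C\mm$ concludes the proof.
\end{proof}

The second lemma computes the symbol of $\sqrt\eps\,\nabla R_\eps$. We extend the operators to complex functions by linearity.

\begin{lemma}\label{le:osc}
Let $f\in\mathcal A$, $a\in L^2(\mm)$ and $\theta_\eps:=e^{if/\sqrt\eps}$. Then
\[
\Big\|\sqrt\eps\,\nabla R_\eps(a\theta_\eps)-ia\theta_\eps\frac{\nabla f}{1+|\nabla f|^2}\Big\|_2\to0\qquad\text{as }\eps\downarrow0 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:res}, the expression inside the norm is a linear function of $a$, bounded uniformly in $\eps$. So we may assume that $a=(1+|\nabla f|^2)c$ with $c\in\mathcal A$. Then $c\theta_\eps\in D(\Delta)$ and
\[
(1-\eps\Delta)(c\theta_\eps)=\theta_\eps\Big(a-i\sqrt\eps\big(c\Delta f+2\la\nabla f,\nabla c\ra\big)-\eps\Delta c\Big).
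\]
By \eqref{eq:res}, $\|R_\eps(a\theta_\eps)-c\theta_\eps\|_{(\eps)}\to0$. It remains to note that $\sqrt\eps\,\nabla(c\theta_\eps)=ic\theta_\eps\nabla f+\sqrt\eps\,\theta_\eps\nabla c$.
\end{proof}

\section{An existence and uniqueness theory in \texorpdfstring{$\RCD(K,\infty)$}{RCD} spaces}
\subsection{Parallel transport along flows}
\begin{proposition}\label{prop:good}
Let $\pi$ be a Lipschitz test plan and $(w_t)$ an admissible field. Let $A$ be a Borel set of curves, all contained in a bounded Borel set $E\subset\X$. If $\pi'_t=\e_t^*w_t$ $\pi$-a.e.\ on $A$ for a.e.\ $t$, then $(A,[0,1])$ is good.
\end{proposition}
\begin{proof}
We may assume $\pi(A)>0$. Fix $\tau\in[0,1]$, $v\in\e_\tau^*L^2(T\X)$ with $|v|\in\{0,1\}$, and $\delta>0$. By Theorem \ref{thm:AT}, applied to the normalized restriction of $\pi$ to $A$, the map $\e_\tau$ is essentially injective on $A$. Since the gradients of elements of $\mathcal A$ generate the tangent module, there are finitely many disjoint Borel sets $E_j\subset E$ and functions $f_j\in\mathcal A$ such that
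\[
\|\one_A(\e_\tau^*\xi-v)\|\le\delta,\qquad\text{where }\xi:=\sum_j\one_{E_j}\nabla f_j .
\]
Define
\[
a_\eps:=\sum_j\one_{E_j}e^{if_j/\sqrt\eps},\qquad\nu^\eps_t\mm:=(F_\tau^t)_*(a_\eps\mm),\qquad Z^\eps_t:=2\,{\rm Im}\Big((\overline{a_\eps}\circ\e_\tau)\,\sqrt\eps\,\e_t^*\nabla R_\eps\nu^\eps_t\Big).
\]
Since $|a_\eps|\le\one_E$, we have $\|\nu^\eps_t\|_\infty\le C$ and $\|\nu_t^\eps\|_1\le\mm(E)$. By Theorem \ref{thm:AT}, the real and imaginary parts of $\nu^\eps$ satisfy the assumptions of Lemma \ref{le:comm}. Hence $Z^\eps\in\HH$ and
\[
\int_0^1\!\int_A|\D Z^\eps_t|^2\,\d\pi\,\d t\le C .
\]
Crucially, $C$ depends neither on $\tau$ and $\eps$, nor on the functions $f_j$ and their number.

Now $\nu^\eps_\tau=a_\eps$. Applying Lemma \ref{le:osc} to each term of $a_\eps$, we get
\[
Z^\eps_\tau\to\e_\tau^*\Big(\frac{2\xi}{1+|\xi|^2}\Big)\qquad\text{as }\eps\downarrow0.
\]
The map $z\mapsto2z/(1+|z|^2)$ is pointwise $2$-Lipschitz and fixes $v$. Hence $\|\one_A(Z^\eps_\tau-v)\|\le3\delta$ for small $\eps$.
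\end{proof}

\begin{theorem}[Parallel transport along flows]\label{thm:flow}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space, $(w_t)$ an admissible field with flow $(F_t^s)$, and $\mu\in\mathscr P(\X)$ a measure with bounded density. Then parallel transport is well posed along $\pi_\mu=(F_0^\cdot)_*\mu$.
\end{theorem}
\begin{proof}
Let $A_j$ be the set of curves contained in the ball $B_j(\bar x)$, for a fixed $\bar x\in\X$. The pairs $(A_j,[0,1])$ are good by Proposition \ref{prop:good}, so Proposition \ref{prop:crit} applies.
\end{proof}

\begin{remark}{\rm
The solution operator commutes with multiplication by indicators of sets of curves. So, by partitioning, it extends to data $\bar V\in\e_\tau^*L^0(T\X)$ and $Y$ with $\int_0^1|Y_t|^2\,\d t<\infty$ $\pi_\mu$-a.e. With $\mu$ equivalent to $\mm$, this is the class of data considered in \cite{CGP21}. In the setting of that paper, the intermediate space of \cite[Section 4.5]{CGP21} lies between $\mathscr H^{1,2}(\pi_\mu)$ and $\mathscr W^{1,2}(\pi_\mu)$, with the same derivative. Theorem \ref{thm:flow} shows that the three spaces coincide, so the two notions of parallel transport agree.}\fr
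\end{remark}

\subsection{Kantorovich potentials with bounded Laplacian}
For $f$ bounded and Lipschitz, let $Q_tf(x):=\inf_yf(y)+\sfd^2(x,y)/2t$ and $Q_0f:=f$. For $t\in[0,1]$ these functions are uniformly bounded and equi-Lipschitz, and they depend continuously on $t$ in the uniform norm. The next lemma is known \cite{MS21,Gig22}; we include its short proof.

\begin{lemma}\label{le:HL}
If $\h_sf\le f+\Lambda s$ for all $s>0$, then $\Delta Q_tf\le\Lambda+4|K|\Lip(f)^2$ for all $t\in[0,1]$.
\end{lemma}
\begin{proof}
For $t>0$ and $x,y\in\X$, \eqref{eq:contr} gives
\[
\h_sQ_tf(x)\le\h_sf(y)+\frac{W_2^2(\h_s\delta_x,\h_s\delta_y)}{2t}\le f(y)+\Lambda s+e^{-2Ks}\frac{\sfd^2(x,y)}{2t}.
\]
Only points with $\sfd(x,y)\le2t\Lip(f)$ matter in the definition of $Q_tf(x)$. Hence $\h_sQ_tf\le Q_tf+\Lambda s+2(e^{-2Ks}-1)\Lip(f)^2$. This also holds for $t=0$, and we conclude by \eqref{eq:gen}.
\end{proof}

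Here is our substitute for Laplacian comparison.

\begin{proposition}\label{prop:abp}
Let $f\le0$ be Lipschitz with bounded support, and put $B:=\{x:\sfd^2(x,\supp f)\le2\|f\|_\infty\}$. For every $L\ge1$ there is a Lipschitz function $\psi$ with $f\le\psi\le0$ and
\[
\mm(\{\psi\ne f\})\le\frac{\mm(B)}L,\qquad\Delta Q_1\psi\le\log L+|K|\,\|f\|_\infty .
\]
\end{proposition}
\begin{proof}
\step{Step 1: a saddle point.} For measures $0\le\sigma\le L\mm|_B$ and bounded Lipschitz functions $\psi$, put
\[
\mathcal F(\sigma,\psi):=\int_BQ_1\psi\,\d\mm+\int(f-\psi)\,\d\sigma,\qquad\Phi(\psi):=\min_\sigma\mathcal F(\sigma,\psi)=\int_BQ_1\psi-L(\psi-f)^+\,\d\mm .
\]
The densities of these measures form a weakly compact convex subset of $L^2(\mm|_B)$. The function $\mathcal F$ is affine and continuous in $\sigma$, and concave and continuous in $\psi$. By the minimax theorem, there is $\sigma$ with $\sup_\psi\mathcal F(\sigma,\psi)=\sup\Phi$.

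The value of $\Phi$ does not decrease if we successively replace $\psi$ with
\[
\psi\vee f,\qquad\psi\wedge0,\qquad f\vee\big(-Q_1(-Q_1\psi)\big).
\]
The first case is clear. For the second, use $Q_1(\psi\wedge0)=(Q_1\psi)\wedge0$, $Q_1\psi\le\psi$ and $L\ge1$. The third replacement decreases $\psi$ and leaves $Q_1\psi$ unchanged. So $\Phi$ has an equi-Lipschitz maximizing sequence with $f\le\psi_k\le0$. A subsequence converges pointwise to some $\psi$, and $\limsup_kQ_1\psi_k\le Q_1\psi$. Thus $\psi$ maximizes $\Phi$, and $(\sigma,\psi)$ is a saddle point.

Since $\sigma$ minimizes $\mathcal F(\cdot,\psi)$, we have $\sigma=L\mm$ on $\{\psi>f\}\subset B$. Since $\psi$ maximizes $\mathcal F(\sigma,\cdot)$, we have $\sigma(\X)=\mm(B)$, as one sees by adding constants. This gives the bound on $\mm(\{\psi\ne f\})$. Moreover, by Kantorovich duality, an optimal coupling of $\mm|_B$ and $\sigma$ is concentrated on
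\[
\Gamma:=\big\{(x,y):Q_1\psi(x)=\psi(y)+\tfrac12\sfd^2(x,y)\big\}.
\]
Outside $B$ we have $Q_1\psi=\psi=0$. Adding the diagonal coupling of $\mm|_{\X\setminus B}$, we obtain a measure $\alpha$ on $\Gamma$ with first marginal $\mm$ and second marginal $\sigma'\le L\mm$. Note that $\sfd^2\le2\|f\|_\infty$ on $\Gamma$.

\step{Step 2: the Laplacian bound.} Let $\phi$ be a Lipschitz probability density with bounded support. Put $\nu:=\phi\mm$, and let $\nu'=\phi'\sigma'$ be the second marginal of $\phi(x)\alpha$. The function $\phi'$ is the conditional expectation of $\phi(x)$ given $y$. So Jensen's inequality gives
\[
\Ent(\nu')\le\int\phi'\log\phi'\,\d\sigma'+\log L\le\Ent(\nu)+\log L .
\]
Moreover,
\[
\int\phi\,\h_sQ_1\psi\,\d\mm-\int\psi\,\d\nu'\le\tfrac12W_2^2(\h_s\nu,\nu'),
\]
with equality at $s=0$ because $\alpha$ is concentrated on $\Gamma$. Differentiating at $s=0$ by means of \eqref{eq:gen} and \eqref{eq:evi}, we get $-\int\la\nabla Q_1\psi,\nabla\phi\ra\,\d\mm\le\log L+|K|\,\|f\|_\infty$.
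\end{proof}

To pass from one-sided to two-sided bounds we use an obstacle-type problem, in the spirit of \cite{GM15}. We first need a cut-off function.

Fix a compact set $\mathcal K\subset\X$. Let $\omega_0\ge0$ be Lipschitz, with bounded support, and equal to $1$ on $\mathcal K$. Then $R_1\omega_0\in\mathcal A\cap L^1$ is positive on $\mathcal K$, so some multiple $\omega$ of it is at least $3$ on $\mathcal K$. Let $\Theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
\[
\chi:=\Theta\circ\omega\in\mathcal A,\qquad\zeta:=\omega\wedge1\in W^{1,2}\cap L^1 .
\]
Then $\chi=1$ on a neighbourhood of $\mathcal K$, while $\chi$ and $\Delta\chi$ vanish outside the set $\{\zeta=1\}$, which has finite measure.

Let $\mathcal G$ be the set of products $\chi g$ with $g$ bounded and Lipschitz. By the Leibniz rule, an upper bound on $\Delta g$ gives one on $\Delta(\chi g)$, which depends also on $\chi$, $\|g\|_\infty$ and $\Lip(g)$. For $g\in\mathcal G$ and $\Lambda>0$, let $T_\Lambda g$ be the unique minimizer in $W^{1,2}(\X)$ of
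\[
u\mapsto\int\tfrac12|\nabla u|^2+\tfrac12(u-g)^2+\Lambda|u-g|\,\d\mm .
\]

\begin{lemma}\label{le:obst}
Let $g\in\mathcal G$, $u:=T_\Lambda g$ and $\Lambda':=\Lambda+2\|g\|_\infty$.
\begin{itemize}
\item[i)] We have $\|u\|_\infty\le\|g\|_\infty$ and $|\h_su-u|\le\Lambda's$. Moreover $\chi u\in\mathcal A$, and both $\Lip(u)$ and $\|\Delta(\chi u)\|_\infty$ are bounded in terms of $K$, $\chi$ and $\Lambda'$.
\item[ii)] If $\beta\in\mathcal G$, $\beta\ge g$ and $\Delta\beta\le\Lambda$, then $u\le\beta$. If $\alpha\in\mathcal G$, $\alpha\le g$ and $\Delta\alpha\ge-\Lambda$, then $u\ge\alpha$.
\item[iii)] If $\Delta g\le\Lambda_0$ with $0\le\Lambda_0\le\Lambda$, then $u\le g$ and $\mm(\{u\ne g\})\le\Lambda_0\|\zeta\|_1/\Lambda$.
\item[iv)] $T_\Lambda$ is continuous from $\mathcal G$, with the uniform norm, to $W^{1,2}(\X)$.
\end{itemize}
\end{lemma}
\begin{proof}
i) The bound on $u$ follows by truncation. Variations along $\phi\in W^{1,2}\cap L^1$ then show that $-\int\la\nabla u,\nabla\phi\ra\,\d\mm=\int p\phi\,\d\mm$ for some $p$ with $\|p\|_\infty\le\Lambda'$. Hence $u=R_1(u-p)$ and $\h_su-u=\int_0^s\h_rp\,\d r$. The claims follow from \eqref{eq:res} and the Leibniz rule.

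ii) Let $\phi:=(u-\beta)^+\in W^{1,2}\cap L^1$. Comparing $u$ with $u-r\phi$ and letting $r\downarrow0$, we get
\[
\int\la\nabla u,\nabla\phi\ra+(u-g)\phi+\Lambda\phi\,\d\mm\le0\le\int\la\nabla\beta,\nabla\phi\ra+\Lambda\phi\,\d\mm .
\]
So $\int|\nabla\phi|^2+\phi^2\,\d\mm\le0$. The other claim is symmetric.

iii) By ii), $u\le g$. For $s>0$ let $\phi:=1\wedge((g-u)/s)$. Comparing $u$ with $u+r\phi$ and letting $r\downarrow0$, we get
\[
\Lambda\int\phi\,\d\mm\le\int\la\nabla u,\nabla\phi\ra\,\d\mm\le\int\la\nabla g,\nabla\phi\ra\,\d\mm=-\int\big\la\nabla g,\nabla((1-\phi)\zeta)\big\ra\,\d\mm\le\Lambda_0\|\zeta\|_1 .
\]
The equality holds by locality, since $\zeta=1$ on $\{g\ne0\}$. Now let $s\downarrow0$.

iv) The functionals are uniformly convex on $W^{1,2}(\X)$. If $g_k\to g$ uniformly, they converge uniformly on $L^\infty$-bounded subsets of their common domain, since $\mm(\{\zeta=1\})<\infty$. So the minimizers converge.
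\end{proof}

\subsection{Parallel transport along geodesics}
Let $\mu_0,\mu_1\in\mathscr P(\X)$ have bounded densities and bounded supports. By \cite{Raj12b,RS14} there is a unique optimal geodesic plan $\pi$ from $\mu_0$ to $\mu_1$, and it is a Lipschitz test plan. We keep this notation for the rest of the section and write $\ell:=\sfd(\gamma_0,\gamma_1)$. Up to a small set of curves, $\pi$ is a flow on the whole of $[0,1]$.

\begin{proposition}\label{prop:lusin}
For every $\delta>0$ there are a Borel set $A$ of geodesics, with $\pi(A)\ge1-\delta$, and functions $\eta_t\in\mathcal A$, $t\in[0,1]$, with the following properties.
\begin{itemize}
\item[i)] The curve $t\mapsto\eta_t$ is continuous in $W^{1,2}(\X)$. The functions $\eta_t$ and $\Delta\eta_t$ are uniformly bounded and vanish outside a fixed set of finite measure. In particular, $(\nabla\eta_t)$ is admissible.
\item[ii)] For $\gamma\in A$ and $s,t\in(0,1)$,
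\begin{equation}\label{eq:pinch}
\eta_s(\gamma_s)-\eta_t(\gamma_t)=\frac{s-t}2\ell^2,\qquad\big|\eta_t(\gamma_s)-\eta_t(\gamma_t)-(s-t)\ell^2\big|\le\frac{(s-t)^2\ell^2}{2t(1-t)} .
\end{equation}
\item[iii)] $\pi'_t=\e_t^*\nabla\eta_t$ $\pi$-a.e.\ on $A$, for a.e.\ $t$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose a compact set $\mathcal K$ containing the curves of a set of $\pi$-measure at least $1-\delta/2$. Let $\chi$ be the associated cut-off.

\step{Step 1: the endpoints.} Say that a pair $(f,g)$ of bounded Lipschitz functions \emph{calibrates} $\gamma$ if $g(y)\le f(x)+\frac12\sfd^2(x,y)$ for all $x,y$, with equality at $(x,y)=(\gamma_0,\gamma_1)$. This property survives each of the following operations:
\begin{itemize}
\item[-] replacing $g$ with $Q_1f$, or $f$ with $-Q_1(-g)$;
\item[-] increasing $f$ without changing $f(\gamma_0)$, or decreasing $g$ without changing $g(\gamma_1)$.
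\end{itemize}
By Kantorovich duality, $\pi$-a.e.\ curve is calibrated by a pair $(f_0,Q_1f_0)$ with $f_0\le0$ of bounded support. To arrange this, subtract a constant from a bounded Lipschitz potential and multiply it by a Lipschitz cut-off equal to $1$ on $\supp\mu_0$. We now make three modifications.

First, Proposition \ref{prop:abp} gives $f_1\ge f_0$ such that $g_1:=Q_1f_1$ has Laplacian bounded above.

Second, put $c:=\inf g_1$ and $g:=c+T_\Lambda(\chi(g_1-c))$, with $\Lambda$ large. By Lemma \ref{le:obst}, $g\le g_1$ and $|\h_sg-g|\le Cs$. Also $g=g_1$ on $\mathcal K$ outside a set of measure $O(1/\Lambda)$.

Third, by Lemma \ref{le:HL}, the function $f_2:=-Q_1(-g)$ has Laplacian bounded below. The previous construction, applied to $-f_2$, gives $f\ge f_2$ with $|\h_sf-f|\le Cs$, and $f=f_2$ on $\mathcal K$ outside a small set.

At each stage, the set of points of $\mathcal K$ where the function is changed can be made as small in $\mm$-measure as we wish. Since $\mu_0,\mu_1\le C\mm$, we can arrange that $(f,g)$ calibrates all the geodesics of a Borel set $A$, all contained in $\mathcal K$, with $\pi(A)\ge1-\delta$.

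\step{Step 2: intermediate times.} Put $\alpha_t:=-Q_{1-t}(-g)$ and $\beta_t:=Q_tf$. The triangle inequality gives $\alpha_t\le\beta_t$. By Lemma \ref{le:HL}, there is $\Lambda$ such that $\Delta(\chi\alpha_t)\ge-\Lambda$ and $\Delta(\chi\beta_t)\le\Lambda$ for all $t\in[0,1]$. Define
\[
\eta_t:=\chi\,T_\Lambda(\chi\beta_t).
\]
Lemma \ref{le:obst} gives i), and shows that $\alpha_t\le\eta_t\le\beta_t$ near $\mathcal K$. Thus, for $\gamma\in A$, $t\in(0,1)$ and $x$ in a neighbourhood of $\mathcal K$,
\[
g(\gamma_1)-\frac{\sfd^2(x,\gamma_1)}{2(1-t)}\le\eta_t(x)\le f(\gamma_0)+\frac{\sfd^2(\gamma_0,x)}{2t}.
\]
At $x=\gamma_t$ both sides equal $f(\gamma_0)+t\ell^2/2$. Taking $x=\gamma_s$ gives ii).

The same bounds show that the slope of $\eta_t$ at $\gamma_t$ is at most $\ell$. So $|\e_t^*\nabla\eta_t|\le\ell=|\pi'_t|$ on $A$. On the other hand, \eqref{eq:pinch} and \eqref{eq:speed} give $\la\e_t^*\nabla\eta_t,\pi'_t\ra=\ell^2$ on $A$ for a.e.\ $t$. This proves iii).
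\end{proof}

\begin{theorem}[Parallel transport along geodesics]\label{thm:geo}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space, and let $\mu_0,\mu_1\in\mathscr P(\X)$ have bounded densities and bounded supports. Then parallel transport is well posed, on the closed interval $[0,1]$, along the optimal geodesic plan from $\mu_0$ to $\mu_1$.
\end{theorem}
\begin{proof}
Let $A_j$ be the set given by Proposition \ref{prop:lusin} with $\delta=1/j$. The pairs $(A_j,[0,1])$ are good by Proposition \ref{prop:good}, and the sets $A_j$ cover $\pi$-almost all curves. Apply Proposition \ref{prop:crit}.
\end{proof}

That existence of parallel transport forces the dimension to be constant was observed in \cite{GP20}.

\begin{corollary}[Constancy of the dimension]\label{cor:dim}
The tangent module of an $\RCD(K,\infty)$ space has constant dimension $n\in\N\cup\{\infty\}$.
\end{corollary}
\begin{proof}
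Suppose that it has dimension $n_i$ on a bounded set $E_i$ of positive measure, for $i=0,1$. Take $\mu_i:=\mm(E_i)^{-1}\mm|_{E_i}$. The pullback of an orthonormal basis is an orthonormal basis, so $\e_i^*L^2(T\X)$ has dimension $n_i$. These two modules are isomorphic by Theorem \ref{thm:geo}. Hence $n_0=n_1$.
\end{proof}

\subsection{The second order differentiation formula}
\begin{theorem}\label{thm:second}
In the setting of Theorem \ref{thm:geo}, the velocity $(\pi'_t)$ is a parallel transport. For every $f\in H^{2,2}(\X)$, the curve $t\mapsto f\circ\e_t$ belongs to $W^{2,2}([0,1],L^2(\pi))$ and
\[
\frac{\d^2}{\d t^2}f\circ\e_t=(\e_t^*\Hess f)(\pi'_t,\pi'_t)\qquad\text{for a.e.\ }t .
\]
\end{theorem}
\begin{proof}
The formula follows from the first claim by \eqref{eq:speed}, \eqref{eq:pull} and \eqref{eq:metric}. Since $\HH=\WW$, it suffices to prove that $\pi'\in\WW$ with $\D\pi'=0$.

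\step{Step 1: reduction.} Let $A$ and $\eta_t$ be as in Proposition \ref{prop:lusin}, let $B\subset A$ be Borel, and let $v\in{\rm TestV}(\X)$. Write
\[
(\e_t)_*(\pi|_B)=\rho_t\mm,\qquad G_t:=\la v,\nabla\eta_t\ra,\qquad\Psi(t):=\int G_t\rho_t\,\d\mm .
\]
As $\delta$ is arbitrary, it is enough to show that, in the sense of distributions on $(0,1)$,
\begin{equation}\label{eq:goal}
\Psi'(t)=\int\la\nabla_{\nabla\eta_t}v,\nabla\eta_t\ra\rho_t\,\d\mm .
\end{equation}
Let $t$ range in a compact subinterval of $(0,1)$. By continuity of translations, we can let $h\downarrow0$ along a sequence for which $\rho_{t+h}\to\rho_t$ in $L^2(\mm)$ for a.e.\ $t$. Put
\[
q:=\frac{\eta_{t+h}-\eta_t}h+\frac12|\nabla\eta_t|^2\in W^{1,2}(\X).
\]
Then
\[
\frac{\Psi(t+h)-\Psi(t)}h=\int\la v,\nabla q\ra\rho_{t+h}\,\d\mm-\int\Hess\eta_t(\nabla\eta_t,v)\rho_{t+h}\,\d\mm+\int_B\frac{G_t\circ\e_{t+h}-G_t\circ\e_t}h\,\d\pi .
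\]
By \eqref{eq:speed} and \eqref{eq:leib}, the sum of the last two terms is uniformly bounded and converges, for a.e.\ $t$, to the right hand side of \eqref{eq:goal}. It remains to show that the first term is uniformly bounded and tends to $0$ for a.e.\ $t$.

\step{Step 2: the error term.} For a.e.\ $t$ we have $\ell^2=|\nabla\eta_t|^2\circ\e_t$ on $A$. So \eqref{eq:pinch} gives, on $A$,
\[
q\circ\e_{t+h}=\tfrac12\big(|\nabla\eta_t|^2\circ\e_{t+h}-|\nabla\eta_t|^2\circ\e_t\big)+O(h).
\]
The functions $|\nabla\eta_t|^2$ are bounded in $W^{1,2}(\X)$. By \eqref{eq:speed}, it follows that
\begin{equation}\label{eq:q1}
\int q^2\rho_{t+h}\,\d\mm\le Ch^2 .
\end{equation}
Next we use the truncation method of Boccardo and Gallou\"et \cite{BG89}. For $M\ge1$ let $q_M:=(-Mh)\vee q\wedge Mh$. Since $\sup_t\|\Delta\eta_t\|_1<\infty$,
\[
\|\nabla q_M\|_2^2=-\int q_M\frac{\Delta\eta_{t+h}-\Delta\eta_t}h\,\d\mm+\frac12\int\big\la\nabla|\nabla\eta_t|^2,\nabla q_M\big\ra\,\d\mm\le CM+C\|\nabla q_M\|_2 .
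\]
Hence $\|\nabla q_M\|_2\le C\sqrt M$. Combining this with \eqref{eq:q1} on the sets $\{2^jMh\le|q|<2^{j+1}Mh\}$, we get
\[
\int_{\{|q|\ge Mh\}}|\nabla q|\rho_{t+h}\,\d\mm\le C\sum_{j\ge0}\frac{(2^{j+1}M)^{1/2}}{2^jM}\le\frac C{\sqrt M}.
\]
For fixed $M$, the functions $q_M$ are bounded in $W^{1,2}(\X)$ and tend to $0$ in $L^2(\mm)$ as $h\downarrow0$. So $\nabla q_M\rightharpoonup0$ in $L^2(T\X)$, and $\int\la v,\nabla q_M\ra\rho_{t+h}\,\d\mm\to0$. Taking $M=1$ gives the uniform bound, and letting $M\to\infty$ gives the convergence.
\end{proof}

\section{Arbitrary test plans in finite dimension}
In this section $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $N<\infty$, not reduced to a point. Let $n$ be its essential dimension \cite{BS20}, which is also the dimension of the tangent module \cite{GP22}. The \emph{regular set} $\mathcal R$ consists of the points whose only tangent space is $\R^n$.

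Let $\pi$ be a Lipschitz test plan. Call $S\subset\X$ \emph{avoided} if $\pi$-a.e.\ curve never meets $S$. Put ${\sf c}(B_r(x)):=\mm(B_r(x))/r$. A curve meeting $B_r(x)$, with $r\le1$, spends a time at least $r/C$ in $B_{2r}(x)$. So, by doubling, the probability of meeting $B_r(x)$ is at most $C{\sf c}(B_r(x))$. Therefore
\begin{equation}\label{eq:avoid}
S\text{ is avoided if it has covers by balls }B_i\text{ of radius at most }1\text{ with }\textstyle\sum_i{\sf c}(B_i)\text{ arbitrarily small.}
\end{equation}
We shall also use the following known facts.
\begin{itemize}
\item[(F1)] The space is locally uniformly doubling and supports a local Poincar\'e inequality \cite{Raj12a}. So each $G\in W^{1,2}(\X)$ has a representative $\tilde G$ that is continuous along $\pi$-a.e.\ curve and has Lebesgue points outside a set of zero capacity. Such a set is avoided. See \cite[Chapters 7 and 9]{HKST15}.
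\end{itemize}
For $u=(u_1,\dots,u_k)\in\mathcal A^k$, let $G_u:=(\la\nabla u_a,\nabla u_b\ra)_{a,b}$, a matrix with entries in $W^{1,2}(\X)$.
\begin{itemize}
\item[(F2)] If $x\in\mathcal R$ and $\delta>0$, then for all small $r$ there is $u\in\mathcal A^n$ with
\begin{equation}\label{eq:split}
\fint_{B_{4r}(x)}|G_u-{\rm Id}|+r^2|\nabla G_u|^2\,\d\mm<\delta .
\end{equation}
This is the existence of splitting maps \cite[Section 1.3]{BPS21}, combined with a cut-off with bounded Laplacian.
\item[(F3)] If $u\in\mathcal A^n$ and $\fint_{B_r(x)}|G_u-{\rm Id}|\,\d\mm\to0$ as $r\downarrow0$, then $x\in\mathcal R$. Indeed, on any tangent space at $x$ the rescaled functions converge to harmonic functions with orthonormal gradients \cite{AH18}. So the tangent space splits off $\R^n$ \cite{ABS19}, and it equals $\R^n$ by lower semicontinuity of the essential dimension \cite{Kit19}.
\end{itemize}

\begin{theorem}\label{thm:finite}
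For a Lipschitz test plan $\pi$ on an $\RCD(K,N)$ space with $N<\infty$, the following are equivalent:
\begin{itemize}
\item[i)] parallel transport is well posed along $\pi$;
\item[ii)] $\HH=\WW$;
\item[iii)] every element of $\e_0^*L^2(T\X)$ is the initial value of a parallel transport;
\item[iv)] $\pi$-a.e.\ curve is contained in $\mathcal R$.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly i) implies ii) and iii).

\step{Step 1: {\rm ii)} implies {\rm i)}.} If $V$ is orthogonal to the first set in \eqref{eq:dense}, then $V\in\WW=\HH$ and $\D V=0$. By \eqref{eq:metric}, $V_0=0$ and so $V=0$. The second set is treated in the same way. Thus \eqref{eq:dense} holds, and Step 2 of the proof of Proposition \ref{prop:crit} applies.

\step{Step 2: {\rm iii)} implies {\rm iv)}.} Transport an orthonormal basis of $\e_0^*L^2(T\X)$. Approximate the resulting $n$ fields in $\HH$ by finite sums of terms $\varphi(t)\one_A\,\e_t^*(g\nabla f)$, with $g$ bounded and Lipschitz and $f\in\mathcal A$. By \eqref{eq:metric}, along a subsequence the Gram matrices of the approximations converge to the identity, uniformly in $t$, for $\pi$-a.e.\ $\gamma$.

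Each of these Gram matrices has the form $M_t\tilde G_u(\gamma_t)M_t^{\rm T}$. Here $u\in\mathcal A^k$ is one of countably many tuples, and the $n\times k$ matrix $M_t$, which depends on $\gamma$, is continuous in $t$. By (F1), for $\pi$-a.e.\ $\gamma$ there is therefore $u$ such that, for every $t$, the point $\gamma_t$ is a Lebesgue point of $G_u$ and $\tilde G_u(\gamma_t)$ has rank at least $n$. Applying (F3) to suitable linear combinations of the $u_a$, we get $\gamma_t\in\mathcal R$.

\step{Step 3: frames at regular points.} Choose a countable set $\mathcal U\subset\mathcal A^n$ such that $\{G_u:u\in\mathcal U\}$ is $W^{1,2}$-dense in $\{G_u:u\in\mathcal A^n\}$. Then \eqref{eq:split} can be achieved with $u\in\mathcal U$. Let $S$ be the set of points $x\in\mathcal R$ that, for every $u\in\mathcal U$, are Lebesgue points of $G_u$ with $\det\tilde G_u(x)=0$. We claim that $S$ is avoided. The proof is a weighted maximal function argument, as in \cite{BPS23}.

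We may assume $N\ge2$. Fix a small $\delta=\delta(K,N)$. Let $S_k$ be the set of $x\in S\cap B_k(\bar x)$ for which \eqref{eq:split} can be achieved for all $r\le1/k$. Then $S=\bigcup_kS_k$.

Take $x\in S_k$, $r\le1/k$ and $u\in\mathcal U$ as in \eqref{eq:split}. For $y\in S_k\cap B_r(x)$, a telescopic sum and the Poincar\'e inequality give
\[
1\le|\tilde G_u(y)-{\rm Id}|\le C\delta+C\sum_{j\ge0}s_j\Big(\fint_{B_{s_j}(y)}|\nabla G_u|^2\,\d\mm\Big)^{1/2},\qquad s_j:=2^{1-j}r .
\]
Hence some $s=s_j$ satisfies $s^2\fint_{B_s(y)}|\nabla G_u|^2\,\d\mm\ge s/(Cr)$, that is,
\[
{\sf c}(B_s(y))\le Cr\int_{B_s(y)}|\nabla G_u|^2\,\d\mm .
\]
By \eqref{eq:split} and the Bishop--Gromov inequality, this forces $(s/r)^{N-1}\le C\delta$, so $5s\le r$. By the Vitali covering lemma, $S_k\cap B_r(x)$ is covered by balls $B_i$, centred in $S_k$ and of radius at most $r$, with
\[
\sum_i{\sf c}(B_i)\le Cr\int_{B_{4r}(x)}|\nabla G_u|^2\,\d\mm\le C\delta\,{\sf c}(B_r(x))\le\tfrac12{\sf c}(B_r(x)).
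\]
Start from a finite cover of $S_k$ by balls of radius $1/k$ centred in $S_k$, and iterate. By \eqref{eq:avoid}, $S_k$ is avoided, and the claim follows.

\step{Step 4: {\rm iv)} implies {\rm i)}.} For $u\in\mathcal U$, $k\ge1$ and a closed interval $I\subset[0,1]$ with rational endpoints, let $A$ be the set of curves with $\det\tilde G_u(\gamma_t)\ge1/k$ for all $t\in I$. By (F1), $A$ is Borel up to a $\pi$-null set. By iv), (F1) and Step 3, these countably many pairs $(A,I)$ satisfy the covering assumption of Proposition \ref{prop:crit}.

They are also good. Let $\tau\in I$ and $|v|\le1$. Since the tangent module has dimension $n$, we can write $\one_Av=\sum_ac_a\,\e_\tau^*\nabla u_a$ with $\|c_a\|_{L^\infty(\pi)}\le C(u,k)$. The field $Z_t:=\sum_ac_a\,\e_t^*\nabla u_a$ belongs to $\HH$ and satisfies $|\D Z_t|\le C\sum_a|\Hess u_a|\circ\e_t$. Proposition \ref{prop:crit} concludes the proof.
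\end{proof}

\begin{corollary}
Let $(\X,\sfd,\mathcal H^N)$ be a non-collapsed $\RCD(K,N)$ space, with singular strata $\mathcal S^k$. Parallel transport is well posed along a Lipschitz test plan if and only if the boundary stratum $\mathcal S^{N-1}\setminus\mathcal S^{N-2}$ is avoided. If this stratum is empty, it is well posed along every Lipschitz test plan.
\end{corollary}
\begin{proof}
By \cite{DPG18}, $\X\setminus\mathcal R=\mathcal S^{N-1}$ and $\mathcal H^{N-1}(\mathcal S^{N-2})=0$. Moreover $\mathcal H^N(B_r(x))\le Cr^N$ for $r\le1$. So $\mathcal S^{N-2}$ is avoided by \eqref{eq:avoid}, and Theorem \ref{thm:finite} applies.
\end{proof}

\begin{remark}{\rm
On $\X=[0,1]$ with the Lebesgue measure, let $\pi$ be the law of the curve $t\mapsto|x-t|$, with $x$ uniformly distributed in $[0,1]$. This is a Lipschitz test plan, and all its curves meet the boundary. So existence of parallel transport fails and $\HH\ne\WW$. Some hypothesis on the plan is therefore needed in Theorems \ref{thm:flow} and \ref{thm:geo}.

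In the other direction, Theorems \ref{thm:flow} and \ref{thm:finite} show that on any $\RCD(K,N)$ space with $N<\infty$, almost every trajectory of an admissible field lies in $\mathcal R$ at all times.}\fr
\end{remark}

\begin{thebibliography}{99}
\bibitem{AGMR15} L.~Ambrosio, N.~Gigli, A.~Mondino, T.~Rajala, \emph{Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem{AH18} L.~Ambrosio, S.~Honda, \emph{Local spectral convergence in ${\rm RCD}^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem{AT14} L.~Ambrosio, D.~Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).
\bibitem{ABS19} G.~Antonelli, E.~Bru\`e, D.~Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).
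\bibitem{BG89} L.~Boccardo, T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
\bibitem{BG26} C.~Brena, L.~Gennaioli, \emph{Improvement of the dimension bound for unweighted RCD spaces}, arXiv:2608.30684.
\bibitem{BDS22} E.~Bru\`e, Q.~Deng, D.~Semola, \emph{Improved regularity estimates for Lagrangian flows on ${\rm RCD}(K,N)$ spaces}, Nonlinear Anal. 214 (2022).
\bibitem{BPS21} E.~Bru\`e, E.~Pasqualetto, D.~Semola, \emph{Rectifiability of ${\rm RCD}(K,N)$ spaces via $\delta$-splitting maps}, Ann. Fenn. Math. 46 (2021).
\bibitem{BPS23} E.~Bru\`e, E.~Pasqualetto, D.~Semola, \emph{Rectifiability of the reduced boundary for sets of finite perimeter over ${\rm RCD}(K,N)$ spaces}, J. Eur. Math. Soc. 25 (2023).
\bibitem{BS20} E.~Bru\`e, D.~Semola, \emph{Constancy of the dimension for ${\rm RCD}(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).
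\bibitem{Cab97} X.~Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{CGP21} E.~Caputo, N.~Gigli, E.~Pasqualetto, \emph{Parallel transport on non-collapsed ${\sf RCD}(K,N)$ spaces}, arXiv:2108.07531.
\bibitem{CN12} T.~H.~Colding, A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{CDL08} G.~Crippa, C.~De~Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).
\bibitem{DPG18} G.~De~Philippis, N.~Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{Gig18} N.~Gigli, \emph{Nonsmooth differential geometry -- an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018).
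\bibitem{Gig22} N.~Gigli, \emph{On the regularity of harmonic maps from ${\sf RCD}(K,N)$ to ${\sf CAT}(0)$ spaces and related results}, arXiv:2204.04317.
\bibitem{GM15} N.~Gigli, S.~Mosconi, \emph{The abstract Lewy--Stampacchia inequality and applications}, J. Math. Pures Appl. 104 (2015).
\bibitem{GP20} N.~Gigli, E.~Pasqualetto, \emph{On the notion of parallel transport on ${\sf RCD}$ spaces}, Rev. Mat. Iberoam. 36 (2020).
\bibitem{GP22} N.~Gigli, E.~Pasqualetto, \emph{Equivalence of two different notions of tangent bundle on rectifiable metric measure spaces}, Comm. Anal. Geom. 30 (2022).
\bibitem{GT21} N.~Gigli, L.~Tamanini, \emph{Second order differentiation formula on ${\sf RCD}^*(K,N)$ spaces}, J. Eur. Math. Soc. 23 (2021).
\bibitem{HKST15} J.~Heinonen, P.~Koskela, N.~Shanmugalingam, J.~Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge University Press, 2015.
\bibitem{Kit19} Y.~Kitabeppu, \emph{A sufficient condition to a regular set being of positive measure on RCD spaces}, Potential Anal. 51 (2019).
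\bibitem{MRS10} B.~Maury, A.~Roudneff-Chupin, F.~Santambrogio, \emph{A macroscopic crowd motion model of gradient flow type}, Math. Models Methods Appl. Sci. 20 (2010).
\bibitem{MS21} A.~Mondino, D.~Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.
\bibitem{Pet98} A.~Petrunin, \emph{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. 8 (1998).
\bibitem{Raj12a} T.~Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem{Raj12b} T.~Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).
\bibitem{RS14} T.~Rajala, K.-T.~Sturm, \emph{Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations 50 (2014).
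\end{thebibliography}
\end{document}
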